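\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\sym}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\title[Quantum group cohomology and theta functions]{Quantum group cohomology and the Fourier coefficients of metaplectic theta functions}
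\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quantum group cohomology, which computes semi-infinite cohomology at positive level, acquires a Frobenius action from its realization on configuration spaces. We use this action to determine the Fourier coefficients of metaplectic theta functions over $\mathbb F_q(T)$. For the $n$-fold cover of a simply-laced group with Coxeter number $h<n$, the coefficients are Frobenius traces on pure lisse sheaves whose monodromy is that of conformal blocks at level $n-h$. For Kubota's theta functions this gives a Ramanujan-type bound and a Sato--Tate law, and shows that a formula in terms of Gauss sums is impossible when $n=5$ or $n\geq7$.
\end{abstract}

\section{Introduction}

\subsection{Basic setup}\label{setup}
Let $\g$ be a simple simply-laced Lie algebra with positive roots $R^+$, simple roots $\alpha_i$, highest root $\theta$, Weyl group $W$ and Coxeter number $h$. Write $\Lambda\supset Q$ for the weight and root lattices, $Q^+$ for the monoid spanned by the $\alpha_i$, and $\hgt$ for the height. Roots have square length $2$. Put $w\cdot\mu=w(\mu+\rho)-\rho$, $R_w=\{\alpha\in R^+:w\alpha<0\}$ and $l(w)=|R_w|$.

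Fix an integer $n>h$ with $n\geq4$. Let $\A$ (resp. $\bar\A$) be the set of dominant weights $\lambda$ with $(\lambda+\rho,\theta)<n$ (resp. $\leq n$).

Let $k=\mathbb F_q$ with $q\equiv1 \pmod{2n}$. Fix a character $\chi$ of $k^\times$ of order $n$ and a nontrivial character $\psi$ of $k$, and put $G_j=\sum_{z\in k^\times}\chi(z)^j\psi(z)$. Over the extension $k_e$ of degree $e$ we use their composites with the norm and the trace. For $f\in k(T)$, let $\ee(f)$ be the value of $\psi$ on the coefficient of $T^{-1}$ in the expansion of $f$ at infinity. For monic $c,f\in k[T]$ put $|c|=q^{\deg c}$ and
\[
\sym uc=\chi\Bigl(\prod_{c(t)=0}u(t)\Bigr),\qquad
g(f,c)=\sum_{u\in(k[T]/c)^\times}\sym uc\,\ee\Bigl(\frac{fu}{c}\Bigr).
\]
Since $\chi(-1)=1$, the residue symbol is symmetric on coprime monic polynomials.

Let $c=(c_i)$ and $r=(r_i)$ be tuples of monic polynomials. For a prime $p$ put $\beta_p=\sum\ord_p(c_i)\alpha_i$, and define $\lambda_p\in\Lambda$ by $(\lambda_p,\alpha_i)=\ord_p(r_i)$. Set $\deg c=\sum(\deg p)\beta_p$ and $\deg r=\sum(\deg p)\lambda_p$. \emph{We always assume that every $\lambda_p$ lies in $\bar\A$.} Following \cite{BBF}, define
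\begin{equation}\label{defH}
H(c;r)=\prod_pH_p\prod_{\{p,p'\}}\sym p{p'}^{(\beta_p,\beta_{p'})-(\beta_p,\lambda_{p'})-(\beta_{p'},\lambda_p)}.
\end{equation}
The second product is over unordered pairs of distinct primes. The factor $H_p$ is zero unless $\beta_p=\lambda_p-w\cdot\lambda_p$ for some $w\in W$, and then
\[
H_p=\prod_{\alpha\in R_w}g\bigl(p^{(\lambda_p+\rho,\alpha)-1},p^{(\lambda_p+\rho,\alpha)}\bigr).
\]
For $\g=\mathfrak{sl}_2$ we have $H(c;r)=g(r,c)$, and the assumption says that $r$ is free of $n$-th powers.

Write $x^\gamma=e^{-n\gamma}$ for $\gamma\in Q$. The \emph{Weyl group multiple Dirichlet series}, its normalized form and its numerator are
\[
Z_r=\sum_c\frac{H(c;r)}{q^{\hgt\deg c}}\,e^{\deg r-\deg c},\qquad
S_r=\frac{Z_r}{\prod_{\alpha>0}(1-x^\alpha)},\qquad
N_r=S_r\prod_{\alpha>0}(1-qx^\alpha).
\]
We write $S_r(\mu)$ for the coefficient of $e^\mu$, and similarly for other series. The usual complex variables are given by $e^{-\alpha_i}=q^{1-s_i}$. The series $N_r$ is a finite sum, and the multiple residue of $S_r$ at $s_i=1+1/n$ is recorded by the \emph{theta coefficients}
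\begin{equation}\label{deftau}
\tau_\mu(r)=\sum_{\gamma\in Q}q^{-\hgt\gamma}N_r(\mu-n\gamma).
\end{equation}
All of them are determined by those with $\mu\in\A$ (Proposition \ref{residues}).

The name comes from the following background. Such Dirichlet series arise as Whittaker coefficients of Borel Eisenstein series on $n$-fold metaplectic covers \cite{Ku,Ho,BBF2,Mc}, and the theta functions are the residues of these Eisenstein series at $s_i=1+1/n$ \cite{KP}. We take \eqref{deftau} as the definition, and the proofs use no automorphic theory.

\subsection{The main result}
Fix a number $m_\lambda\geq0$ for each nonzero $\lambda\in\bar\A$. Let $\CC$ be the variety of those $r$ having exactly $m_\lambda$ geometric roots of weight $\lambda$. It is a space of labelled configurations in $\mathbb A^1$, and $\pi_1(\CC(\C))$ is the group of braids preserving the labels. List the labels as $\lambda_1,\lambda_2,\dots$.

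Let $v$ be a root of unity whose square has order $n$. Consider the module $M=\bigotimes_aL(\lambda_a)$ over Lusztig's quantum group at $v$. For $\nu\in\A$, let $\V_\nu$ be the quotient of $\Hom(L(\nu),M)$ by the subspace of maps that are not split injective. The braid group acts on $\V_\nu$. For $v=e^{\pi i/n}$ this is the quantum group model of the space of conformal blocks of $\hat\g$ at level $n-h$, and its dimension is a Verlinde number.

\begin{Theorem}\label{main}
For each $\nu\in\A$ there is a lisse $\overline{\mathbb Q}_\ell$-sheaf $\VV_\nu$ on $\CC$, pure of weight $0$ and of rank $\dim\V_\nu$, such that
\[
\tau_\nu(r)=\tr(\Fr_r,\VV_\nu)
\]
for every finite extension $k_e$ and every $r\in\CC(k_e)$. For a suitable $v$, its geometric monodromy group is the Zariski closure of the image of the braid group acting on $\V_\nu$, with the action twisted by a character of finite order. In particular $|\tau_\nu(r)|\leq\dim\V_\nu$.
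\end{Theorem}

\subsection{Kubota's theta functions}
The case $\g=\mathfrak{sl}_2$ is the problem raised by Kubota's work \cite{Ku}. By the periodicity theorem of \cite{KP}, it is enough to consider $r$ free of $n$-th powers. For $n=3$ the coefficients are Gauss sums \cite{Pa1}. For $n\geq4$ the Hecke relations no longer determine them. Formulas have been proposed for $n=4$ and $n=6$, and established over the rational function field \cite{EP,Ho,CFH}. For other $n$ we know of no earlier description, even a conjectural one.

\begin{Theorem}\label{rankone}
Let $\g=\mathfrak{sl}_2$, $n\geq4$ and $0\leq\nu\leq n-2$.
\begin{enumerate}
\item For every $r$ free of $n$-th powers, $|\tau_\nu(r)|\leq\bigl(2\cos\frac\pi n\bigr)^{\deg r}$.
\item Let $n\neq4,6$ and $m\geq5$, and suppose that $D=\dim\V_\nu$ is nonzero for $M=L(1)^{\otimes m}$. Let $r$ range over the monic squarefree polynomials of degree $m$, or over the irreducible ones. As $q\to\infty$, the distribution of $|\tau_\nu(r)|$ tends to that of $|\tr U|$ for a Haar random matrix $U\in U(D)$.
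\item If $n=4$ or $6$, the number of values of $\tau_\nu$ on squarefree polynomials of degree $m$ is bounded independently of $q$.
\end{enumerate}
\end{Theorem}

The functional equation alone bounds $\tau_\nu(r)$ by about $|r|^{1/4}$. Part (1) replaces the exponent by one smaller than $\log2/\log q$.

Parts (2) and (3) explain why formulas were found only for $n=3,4,6$. Consider a sum, over factorizations of a squarefree $r$, of products of Gauss sums $g(1,c)$ and residue symbols, with coefficients depending only on the field, the characters and the degrees. In a fixed degree it takes a number of values bounded independently of $q$. By (2), no such expression can equal $\tau_\nu$ for all $q$ when $n=5$ or $n\geq7$ and $D\geq2$.

\subsection{Semi-infinite cohomology}
Our starting point is Liu's formula \cite{Liu} at a positive level $\kappa$:
\[
\mathfrak C^{\frac\infty2}_{!*}(\mathfrak n(\mathcal K),\mathbb M)^\mu\cong \mathrm C^\bullet(\uu^+,\mathrm{KL}^\kappa_G(\mathbb M))^\mu .
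\]
Here $\uu^+$ is the positive part of the small quantum group. The formula was motivated by quantum geometric Langlands, whose arithmetic counterpart is the theory of metaplectic forms. We pass from one to the other by taking Frobenius traces.

By \cite{BFS}, the space $H^\bullet(\uu^+,M)_\mu$ is the cohomology of an intersection complex on a configuration space. Over $k$, the trace of Frobenius on it is $S_r(\mu)$ (Theorem \ref{trace}). The residue is governed by the top cohomology as $\mu\to-\infty$. We show that this top cohomology sees only the summands $L(\nu)$ of $M$ with $\nu\in\A$, which correspond to the integrable modules of level $\kappa=n-h$. This identifies the leading weight of the residue with $\V_\nu$. Poincar\'e duality and the functional equations then show that the residue is self-dual, so it has no terms of lower weight. Only the quantum group side of Liu's formula enters the proofs.

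\subsection{Earlier work}
The functional equations in Section \ref{sec:FE} are those of Hoffstein and Patterson in rank one \cite{Ho,Pa2}, and of \cite{BBF,CG} in general. We reprove them in the form we need. Patterson \cite{Pa3} related theta coefficients of small degree to Selberg character sums.

Sawin \cite{Sa}, building on work of Diaconu and Pa\c{s}ol, constructed multiple Dirichlet series from intersection complexes. Sawin and Whitehead \cite{SW} connected these series with Nichols algebras. Theorem \ref{trace} is a twisted version of their description, and its proof uses the same induction by duality and weights.

Lysenko \cite{Ly} studied metaplectic Eisenstein and theta sheaves, and Buciumas and Patnaik \cite{BP} related local metaplectic Whittaker functions to tilting modules. Proposition \ref{top} is in the spirit of Ostrik's work on support varieties \cite{Os}.

The new points are the identification of the residues with conformal blocks, their purity, and the consequences in Theorem \ref{rankone}. We do not treat number fields, curves of positive genus, or non-simply-laced groups.

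\subsection{Structure}
Sections \ref{alg} and \ref{geo} contain the algebraic and geometric preparations. Section \ref{sec:trace} expresses the Dirichlet series through quantum group cohomology. Theorem \ref{main} is proved in Section \ref{sec:main}, and Theorem \ref{rankone} in Section \ref{sec:rankone}.

\section{Preparation: algebraic constructions}\label{alg}

\subsection{Weights}
Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\C$, with $\ell\nmid q$. Let $K$ be the integral group ring of the group of complex numbers $\omega$ with $|\omega|=q^{j/2}$ for some $j\in\Z$. We call $j$ the weight of $[\omega]$. An element $y=\sum m_j[\omega_j]$ is determined by the numbers $y_e=\sum m_j\omega_j^e$. We use this to regard quantities defined over all the fields $k_e$ as elements of $K$. For instance $q\in K$, and $-G_j$ is a basis element of $K$ by the Hasse--Davenport relation.

Put $\rk y=\sum m_j$, and let $\dagger$ be the ring involution $[\omega]\mapsto[1/\bar\omega]$. It reverses weights. We have $q^\dagger=q^{-1}$, and $(G_j/q)^\dagger=G_j$ for $n\nmid j$. For $\lambda\in\bar\A$ put
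\[
\Gamma_w(\lambda)=\prod_{\alpha\in R_w}G_{(\lambda+\rho,\alpha)}.
\]

\subsection{Quantum groups}
We use the following standard facts \cite{An1,An2,AP}.
\begin{itemize}
\item[(Q1)] For $\lambda\in\bar\A$, the module $L(\lambda)$ is a Weyl module and stays simple over the small quantum group. By the linkage principle, the weights of $H^\bullet(\uu^+,L(\lambda))$ lie in $W\cdot\lambda+nQ$.
\item[(Q2)] The module $M$ is tilting, and $M\cong M'\oplus\bigoplus_{\nu\in\A}\V_\nu\otimes L(\nu)$. Each indecomposable summand of $M'$ is a summand of $L(\sigma)\otimes E$ for some $\sigma\in\bar\A\setminus\A$ and some finite-dimensional $E$.
\item[(Q3)] $\dim\V_\nu$ is the sum of the coefficients of $\operatorname{ch}M\cdot\prod_{\alpha>0}(1-e^{-\alpha})$ over the coset $\nu+nQ$.
\end{itemize}
The second statement of (Q2) comes from the construction of indecomposable tilting modules by translation functors, whose first step is a translation onto the wall $(\sigma+\rho,\theta)=n$. Statement (Q3) is the quantum Racah formula.

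\subsection{Functional equations}\label{sec:FE}

\begin{Lemma}\label{kubota}
Let $f$ be monic of degree $m$. Put $E_d=q^{-d}\sum_{\deg c=d}g(f,c)$, with $E_d=0$ for $d<0$, and let $a=2d-m-1$. If $a=0$ then $E_d=0$. If $a>0$ then
\[
E_d=G_aE_{d-a}+(q-1)\sum_{0<jn<a}E_{d-jn}.
\]
\end{Lemma}

\begin{proof}
Let $c$ be monic of degree $d$, and let $u$ be prime to $c$ with $\deg u<d$. There is a unique triple $(c',u',z)$ with $c'$ monic of degree $d'<d$, $\deg u'<d'$, $z\in k^\times$ and $uc'-u'c=z$. Each such triple with $u'$ prime to $c'$ arises from $q^{d-d'}$ pairs $(c,u)$. The corresponding $c$ differ by the multiples of $c'$ of degree less than $d$.

Reciprocity gives $\bigl(\frac uc\bigr)=\chi(z)^{d-d'}\bigl(\frac{u'}{c'}\bigr)$, and $u/c=u'/c'+z/(cc')$. Hence
\[
E_d=\sum_{d'<d}q^{-d'}\sum_{c',u'}\sym{u'}{c'}\ee\Bigl(\frac{fu'}{c'}\Bigr)\sum_{z}\chi(z)^{d-d'}\operatorname*{Avg}_c\ \ee\Bigl(\frac{zf}{cc'}\Bigr).
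\]
Put $s=m+1-d-d'$. The average is $1$ if $s<0$ and $\psi(z)$ if $s=0$. If $s>0$, then $s\leq d-d'$ because $a\geq0$. The coefficient of $T^{d-d'-s}$ in $c/c'$ then varies freely, and it enters the residue of $f/(cc')$ linearly with coefficient $-1$. So the average is $0$. Summing over $z$ gives the lemma.
\end{proof}

Let $S$ be a formal series supported in a translate of $-Q^+$. Fix $i$ and a line $\mu+\Z\alpha_i$. Write $S[a]$ for the coefficient at the point of this line where $(\mu+\rho,\alpha_i)=a$. Formulas involving $S[a]$ are imposed only for $a$ of the parity occurring on the line. Call $S$ \emph{$i$-symmetric} if on every line $S[0]=S[2n]$ and, for $a>0$,
\begin{equation}\label{FE}
S[-a]-qS[2n-a]=G_a\bigl(S[a]-S[a+2n]\bigr)-(q-1)S[a+2n-2b],
\end{equation}
where $b\equiv a \pmod n$ and $0<b\leq n$.

\begin{Lemma}\label{strings}
$S$ is $i$-symmetric if and only if the following hold on every line, for all $t$.
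\begin{enumerate}
\item $S[-nt]=S[n(t+2)]$.
\item For $0<b<n$, put $A_t=S[b-nt]$, $B_t=S[-b-nt]/G_b$ and $X_t=A_t+qB_t-q(A_{t-2}+qB_{t-2})$. Then $X_t=X_{-t}$ and $B_t-A_t=B_{-t-2}-A_{-t-2}$.
\end{enumerate}
In particular, $i$-symmetry is preserved on multiplying by $\prod_{\alpha\in R^+\setminus\{\alpha_i\}}\phi(x^\alpha)$, for any power series $\phi$.
\end{Lemma}

\begin{proof}
For $a=nt$, equation \eqref{FE} says that $\delta_t=S[-nt]-S[n(t+2)]$ satisfies $\delta_t=q\delta_{t-2}$ for $t\geq1$. Since $\delta_{-1}=0$ automatically, and $\delta_0=0$ is the condition $S[0]=S[2n]$, this is (1).

For $a=nt+b$ and $a=nt-b$, using $G_bG_{-b}=q$, equation \eqref{FE} reads
\begin{align*}
B_t-qB_{t-2}&=A_{-t}-A_{-t-2}-(q-1)B_{-t-2}&&(t\geq0),\\
A_t-qA_{t-2}&=q(B_{-t}-B_{-t-2})-(q-1)A_{-t}&&(t\geq1).
\end{align*}
Now put $\delta_t=(B_t-A_t)-(B_{-t-2}-A_{-t-2})$. For $t\geq1$, the second equation plus $q$ times the first is $X_t=X_{-t}$, and their difference is $\delta_t=q\delta_{t-2}$. For $t=0$ the first equation is $\delta_0=0$, and again $\delta_{-1}=0$. This gives (2).

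Finally, the product in the last assertion is invariant under $s_i$. Multiplication by $x^\gamma+x^{s_i\gamma}$ is a sum of two opposite shifts of $t$, so it preserves (1) and (2).
\end{proof}

\begin{Proposition}\label{Ssym}
$S_r$ is $i$-symmetric for every $i$.
\end{Proposition}

\begin{proof}
Call $c^0$ reduced if, at every prime, $\beta_p=\lambda_p-w_p\cdot\lambda_p$ with $l(s_iw_p)>l(w_p)$. For such $c^0$ put $f=\prod_pp^{j_p}$, where $j_p=(w_p\cdot\lambda_p,\alpha_i)$. Then $0\leq j_p\leq n-1$, so $g(p^{j_p},p^l)\neq0$ exactly for $l=0$ and $l=j_p+1$. Multiplying $c^0_i$ by $p^{j_p+1}$ replaces $w_p$ by $s_iw_p$.

Thus every $c$ with $H(c;r)\neq0$ is obtained, uniquely, by multiplying the $i$-th entry of a reduced $c^0$ by a polynomial $c'$ with $g(f,c')\neq0$. If $l_p=\ord_pc'$, the exponent in \eqref{defH} changes by $2l_pl_{p'}-l_pj_{p'}-l_{p'}j_p$. Hence $H(c;r)=H(c^0;r)\,g(f,c')$.

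Since $\deg f=(\deg r-\deg c^0,\alpha_i)$, the term with $\deg c'=d$ sits at the point of its line with coordinate $\deg f+1-2d$. Lemma \ref{kubota}, with its sum telescoped, now says that $Z_r/(1-x^{\alpha_i})$ is $i$-symmetric. Apply Lemma \ref{strings}.
\end{proof}

\subsection{Residues}
Call $\mu$ \emph{singular} if $n$ divides $(\mu+\rho,\alpha)$ for some root $\alpha$. A nonsingular weight is uniquely of the form $w\cdot\nu-n\gamma$ with $w\in W$, $\nu\in\A$ and $\gamma\in Q$.

\begin{Proposition}\label{residues}
\begin{enumerate}
\item $N_r$ has finite support, bounded in terms of $\deg r$.
\item $\tau_\mu=0$ for singular $\mu$, and $\tau_{w\cdot\nu}=\Gamma_w(\nu)\tau_\nu$ for $\nu\in\A$.
\item For $\nu\in\A$, the following Laurent polynomial is $W$-invariant:
\[
P_\nu(x)=\sum_{w\in W}q^{l(w)}\Gamma_w(\nu)^{-1}\sum_{\gamma\in Q}N_r(w\cdot\nu-n\gamma)x^\gamma .
\]
\end{enumerate}
\end{Proposition}

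\begin{proof}
For each $i$ we can write $N_r=(1-qx^{\alpha_i})S'$ with $S'$ an $i$-symmetric series.

(1) If $a>0$ and $N_r[-a]\neq0$, then \eqref{FE} gives $S'[a']\neq0$ for some $a'\geq a$. For the largest such $a'$ we have $N_r[a']\neq0$. So for each $\mu$ in the support of $N_r$, the support meets $s_i\cdot\mu+\Z_{\geq0}\alpha_i$. Let $\varphi(\eta)$ be the supremum of $(\mu+\rho,\eta)$ over the support. Then $\varphi(s_i\eta)\leq\varphi(\eta)$ whenever $(\eta,\alpha_i)\geq0$. By induction on length, $\varphi(w\eta)\leq\varphi(\eta)\leq(\deg r+\rho,\eta)$ for all dominant $\eta$ and all $w$.

(2) By Lemma \ref{strings}, the sequences $S'[nt]$ and $B_t-A_t$ have finite support on each line, since they are symmetric and vanish far in one direction. The corresponding parts of $N_r$ are therefore divisible by $1-qx^{\alpha_i}$, which vanishes at $x^{\alpha_i}=q^{-1}$. So $\tau_\mu=0$ if $n$ divides $(\mu+\rho,\alpha_i)$. Otherwise $\tau_{\mu-b\alpha_i}=G_b\tau_\mu$, where $b\equiv(\mu+\rho,\alpha_i)\pmod n$ and $0<b<n$. Both claims follow by applying simple reflections.

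(3) Pair $w$ with $s_iw$, where $l(s_iw)>l(w)$, and put $b=(w(\nu+\rho),\alpha_i)$. Then $\Gamma_{s_iw}(\nu)=G_b\Gamma_w(\nu)$. The contribution of the pair to the coefficient of $x^\gamma$ is $q^{l(w)}\Gamma_w(\nu)^{-1}X_t$ with $t=(\gamma,\alpha_i)$. It is invariant under $s_i$ because $X_t=X_{-t}$.
\end{proof}

Write $\gamma\gg0$ if all coordinates of $\gamma$ in the basis of simple roots are large. Expanding $N_r/\prod(1-qx^\alpha)$ gives
\begin{equation}\label{limit}
q^{-\hgt\gamma}S_r(\mu-n\gamma)\longrightarrow\tau_\mu(r)\prod_{\hgt\alpha>1}(1-q^{1-\hgt\alpha})^{-1}.
\end{equation}
Once we know that the coefficients lie in $K$, this holds in the following sense. For each $C$, the two sides agree in weights $\geq-C$ when $\gamma\gg0$. The threshold depends only on $C$, $\mu$, $\deg r$ and a bound for the weights of the coefficients of $N_r$.

\section{Preparation: geometric constructions}\label{geo}

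\subsection{Configuration spaces}
Let $\beta=\sum d_i\alpha_i\in Q^+$ and $d=\hgt\beta$. Let $Y_\beta$ be the affine space of tuples $c$ of degree $\beta$. We say that the roots of $c_i$ have colour $i$. Consider the open subset of $Y_\beta\times\CC$ where $\prod c_i$ is squarefree and prime to $\prod r_i$. It carries a rank one sheaf $\LL$ with trace function
\[
\prod_i\epsilon(c_i)\,\chi(\disc c_i)\sym{r_i}{c_i}^{-1}\prod_{i<j}\sym{c_i}{c_j}^{(\alpha_i,\alpha_j)},
\]
where $\epsilon(c_i)$ is the sign of Frobenius acting on the roots of $c_i$. Let $\II$ be its intermediate extension, shifted so as to restrict to $\LL$ in degree $0$. Let $\pi$ be the projection to $\CC$. For $\mu=\deg r-\beta$ define
\[
\HH^i_\mu=R^{d+i}\pi_!\II\otimes(\text{the constant sheaf on which Frobenius acts by }(-G_1/q)^d).
\]
By \cite{De,BBD}, $\HH^i_\mu$ has weights $\leq i$.

The complex analogue of $\LL$ is determined by a primitive $n$-th root of unity $\xi$. Its monodromy is $-\xi$ for the exchange of two points of the same colour. It is $\xi^{(\alpha_i,\alpha_j)}$ for a loop of a point of colour $i$ around one of colour $j$, and $\xi^{-(\lambda_a,\alpha_i)}$ for a loop around the $a$-th root of $r$.

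\begin{Theorem}[{\cite[Parts II--IV]{BFS}}]\label{BFS}
Over $\C$, for a suitable $v$ with $v^2=\xi^{\pm1}$, there are isomorphisms
\[
H^{d+i}_c(Y_\beta,\II)\cong H^i(\uu^+,M)_\mu .
\]
As $r$ varies, the monodromy on the left is the action induced by the braiding of $M$, up to a character of finite order.
\end{Theorem}

In \cite{BFS} the theorem is formulated with ordinary cohomology and the homology of $\uu^-$. The version above follows by Verdier duality and contragredient duality. The hypothesis $n\geq4$ comes from that reference.

\begin{Lemma}\label{spec}
The restriction of $\II$ to a fibre of $\pi$ is the intermediate extension on that fibre. The sheaves $\HH^i_\mu$ are lisse. Their ranks, their geometric monodromy groups, and the Betti numbers of their tensor constructions are the same as over $\C$.
\end{Lemma}

\begin{proof}
Work over $\Z[\mu_{2n},1/2n\ell]$ and order the roots of $c$ and of $r$. Finite pushforward commutes with intermediate extension. So $\II$ is an isotypic summand of the pushforward of the intermediate extension of a Kummer sheaf on the complement of a hyperplane arrangement. Stratify by the coincidences among the roots.

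Call a sheaf on a stratum elementary if it is a tensor product of Kummer sheaves of differences of roots and a lisse sheaf pulled back from the base. Every stratum has a Fulton--MacPherson compactification with relative normal crossings boundary, along which elementary sheaves are tame. Hence their direct images commute with base change, and their images under $R\pi_!$ are lisse.

Near a smaller stratum, the arrangement is the product of that stratum with a central arrangement defined over $\Z$. So the cohomology sheaves of these direct images are again elementary on each stratum. Deligne's formula for the intermediate extension, by successive direct images and truncations, now shows that $\II$ and $R\pi_!\II$ commute with base change and that the latter is lisse.

The ordered cover of $\CC$ also has a relative normal crossings compactification. The last assertion follows from tame specialization \cite[\S8.17]{Ka1}.
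\end{proof}

\subsection{One marked point}
Write $t_\II$ for the trace function and put $F(c;r)=G_1^d\,t_\II(c,r)$. Let $T^\beta$ and $T^\lambda$ denote the tuples $c$ and $r$ of these degrees consisting of powers of $T$. Put
\[
y_\lambda(\beta)=q^{-d}F(T^\beta;T^\lambda)\in K .
\]
We will use the fact that the dual of $\II$ is $\II'(d)[2d]$, where $\II'$ has the complex conjugate trace function \cite[Lemma 1.8.1]{Ka2}.

\begin{Lemma}\label{cone}
Let $r=T^\lambda$.
\begin{enumerate}
\item $\sum_{c\in Y_\beta(k)}q^{-d}F(c;r)=y_\lambda(\beta)^\dagger$, and the stalk of $\HH^i_\mu$ at $r$ is pure of weight $i$.
\item If $\beta\neq0$, then $y_\lambda(\beta)$ has weights $\leq-1$. If $\lambda=0$ and $d\geq2$, it has weights $\leq-2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Scaling the roots by $n$-th powers preserves $\II$ and contracts $Y_\beta$ to $T^\beta$. So $H^j(Y_\beta,\II)$ is the degree $j$ cohomology of the stalk at $T^\beta$, and likewise for $\II'$. The former has weights $\geq j$ and the latter has weights $\leq j$, so both are pure. Poincar\'e duality gives (1).

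The support condition for intermediate extensions puts the stalk in degrees $\leq d-1$. If $\lambda=0$, the stalk is the same along the curve of translates of $T^\beta$, so for $d\geq2$ it lies in degrees $\leq d-2$. This gives (2).
\end{proof}

\begin{Lemma}\label{factor}
$F(c;r)$ is given by formula \eqref{defH}, with $H_p$ replaced by
\begin{equation}\label{Fp}
\sym{dp/dT}{p}^{\frac12(\beta_p,\beta_p)-(\beta_p,\lambda_p)}\,|p|^{\hgt\beta_p}\,y_{\lambda_p}(\beta_p)_{\deg p}.
\end{equation}
\end{Lemma}

\begin{proof}
Near $c$, the space $Y_\beta$ is \'etale locally the product of the spaces $Y_{\beta_p}$, one for each geometric root of each $p$. On this product, $\LL$ is the external product of the sheaves with one marked point, tensored with a rank one sheaf that is lisse at $c$. The latter is built from the differences of points in distinct clusters. Intermediate extension commutes with \'etale pullback, with external products and with such twists.

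Frobenius permutes the $\deg p$ factors belonging to $p$ cyclically. Its trace on their tensor product is the trace of its $(\deg p)$-th power on one factor. The lisse twist contributes the symbols in \eqref{defH} from pairs of distinct primes, and the symbol in \eqref{Fp} from pairs of roots of $p$. Through $\epsilon$ it also contributes the sign $(-1)^{(\deg p-1)\hgt\beta_p}$. This sign is absorbed by the Hasse--Davenport relation $(G_1)_e=(-1)^{e-1}G_1^e$.
\end{proof}

\section{Dirichlet series vs quantum group cohomology}\label{sec:trace}

Define $a_\lambda(\beta)\in K$ and a series $S^\lambda$ by
\begin{equation}\label{local}
\sum_\beta a_\lambda(\beta)e^{\lambda-\beta}=\frac{\sum_wq^{-l(w)}\Gamma_w(\lambda)e^{w\cdot\lambda}}{\prod_{\alpha>0}(1-q^{-1}x^\alpha)},\qquad
S^\lambda=\sum_\beta a_\lambda(\beta)^\dagger e^{\lambda-\beta}.
\end{equation}
By inspection, $a_\lambda(\beta)$ satisfies the weight bounds of Lemma \ref{cone}(2).

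\begin{Theorem}\label{trace}
We have $y_\lambda(\beta)=a_\lambda(\beta)$ and $S_{T^\lambda}=S^\lambda$. For all $r$ and $\mu$,
\[
S_r(\mu)=\sum_i(-1)^i\tr(\Fr_r,\HH^i_\mu).
\]
\end{Theorem}

\begin{proof}
\emph{Step 1: reduction to the first assertion.} Define $H^*(c;r)$ by the formula of Lemma \ref{factor}, with $a$ in place of $y$. For $j\geq1$ we have
\[
g(p^{j-1},p^j)=\sym{dp/dT}p^j|p|^{j-1}(G_j)_{\deg p}.
\]
For $\beta=\lambda-w\cdot\lambda$ we have
\[
\tfrac12(\beta,\beta)-(\beta,\lambda)=\hgt\beta=\sum_{\alpha\in R_w}(\lambda+\rho,\alpha).
\]
So the numerator in \eqref{local} reproduces $H_p$. The denominator shifts $\beta_p$ by elements of $nQ$, which changes none of the residue symbols. Since $\prod_p(1-|p|^{-1}x^{(\deg p)\alpha})=1-x^\alpha$, we obtain
\[
S_r(\deg r-\beta)=q^{-d}\sum_{c\in Y_\beta(k)}H^*(c;r).
\]
If $y=a$ then $F=H^*$, and the last assertion follows from the Grothendieck trace formula.

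\emph{Step 2: $S^\lambda$ is $i$-symmetric for all $i$.} Pair $w$ with $s_iw$, and remove the factors of the denominator with $\alpha\neq\alpha_i$. We are left with multiples of the series
\[
\frac{e^\mu+(G_b/q)^\dagger e^{s_i\cdot\mu}}{1-qx^{\alpha_i}},\qquad b=(\mu+\rho,\alpha_i)\in[1,n].
\]
For $b<n$ this series has $A_t=B_t$, and $X_t=0$ for $t\neq0$. For $b=n$ we have $(G_b/q)^\dagger=-q$, and the series equals $e^\mu$. In both cases Lemma \ref{strings} applies.

\emph{Step 3: induction.} We prove $y_\lambda(\beta)=a_\lambda(\beta)$ and $S_{T^\lambda}(\lambda-\beta)=a_\lambda(\beta)^\dagger$ by induction on $d=\hgt\beta$, over all the fields $k_e$ at once. For each $\beta$ we treat $\lambda=0$ first. The case $\beta=0$, and the case $\lambda=0$, $d=1$, are immediate. In the remaining cases write $y$ and $a$ for the two quantities to be compared, and put $\mu=\lambda-\beta$.

By Lemma \ref{factor} and the cases already treated, $F(c;T^\lambda)=H^*(c;T^\lambda)$ except possibly at $c=T^\beta$ and, when $\lambda=0$, at its translates. Let $\varepsilon$ be the number of these points, so $\varepsilon=q$ if $\lambda=0$ and $\varepsilon=1$ otherwise. Summing over $c$ and using Lemma \ref{cone}(1), we get
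\begin{equation}\label{key}
y^\dagger-\varepsilon y=S_{T^\lambda}(\mu)-\varepsilon a .
\end{equation}

Suppose $\mu$ is not dominant, and choose $i$ with $(\mu+\rho,\alpha_i)\leq0$. Then $i$-symmetry expresses the coefficient at $\mu$ through coefficients at higher weights. By Proposition \ref{Ssym}, Step 2 and induction, $S_{T^\lambda}(\mu)=a^\dagger$. Thus $(y-a)^\dagger=\varepsilon(y-a)$. The left side has positive weights and the right side has weights $\leq0$. Hence $y=a$.

Suppose $\mu$ is dominant. Then $\mu\in\bar\A$, because $(\beta,\theta)\geq0$. Since $\mu\neq\lambda$ and the closed alcove is a fundamental domain, $\mu\notin W\cdot\lambda+nQ$. So $a=0$. By Theorem \ref{BFS}, Lemma \ref{spec} and (Q1), all $\HH^i_\mu$ vanish, so $y=0$ by Lemma \ref{cone}(1). Finally \eqref{key} gives $S_{T^\lambda}(\mu)=0$.
\end{proof}

\section{Theta coefficients vs conformal blocks}\label{sec:main}

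Fix $\nu\in\A$ and $r\in\CC(k)$. We may assume $\deg r-\nu\in Q$, since otherwise $\tau_\nu$ and $\V_\nu$ both vanish. By Theorem \ref{trace}, the coefficients of $S_r$ and $N_r$ lie in $K$, and so does $\tau_\nu=\tau_\nu(r)$.

\subsection{Self-duality}

\begin{Proposition}\label{selfdual}
$\tau_\nu^\dagger=\tau_\nu$.
\end{Proposition}

\begin{proof}
Let $w_0$ be the longest element of $W$, let $l_0=l(w_0)$, and put $\nu^*=-w_0\nu\in\A$. Take $\mu\in w_0\cdot\nu+nQ$ and $\beta=\deg r-\mu$. Let $\bar\II$ be the intermediate extension of $\LL$ to $\bar Y_\beta=\prod_i\operatorname{Sym}^{d_i}\mathbb P^1$, and put
\[
J(\mu)=(G_1/q)^d\sum_{z\in\bar Y_\beta(k)}t_{\bar\II}(z),
\]
with $J(\mu)=0$ if $\beta\notin Q^+$. Since $\bar Y_\beta$ is proper, Poincar\'e duality gives $J(\mu)^\dagger=J(\mu)$.

In the coordinate $1/T$, the exponent of $\LL$ at infinity for a point of colour $i$ is
\[
(\mu+2\rho,\alpha_i)\equiv-(\nu^*,\alpha_i)\pmod n .
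\]
So infinity behaves as a marked point of weight $\nu^*$. Consider the stratum $Y_{\beta-\beta'}$ where $\beta'$ of the points lie at infinity. As in Lemma \ref{factor}, the restriction of $\bar\II$ to it is the sheaf $\II$ of $Y_{\beta-\beta'}$, tensored with the stalk at $T^{\beta'}$ for the tuple $T^{\nu^*}$. There is no further twist, since the remaining factors are Kummer sheaves of functions equal to $\pm1$ on the stratum. By Theorem \ref{trace},
\[
J(\mu)=\sum_{\beta'}a_{\nu^*}(\beta')\,S_r(\mu+\beta').
\]

The set $R_{ww_0}$ equals $-w_0(R^+\setminus R_w)$. Hence $\Gamma_w(\nu^*)\Gamma_{ww_0}(\nu)=\Gamma_{w_0}(\nu)$ and $l(w)+l(ww_0)=l_0$. Also $w_0\cdot\nu+(\nu^*-w\cdot\nu^*)=ww_0\cdot\nu$. Substituting \eqref{local}, we find
\[
\sum_\gamma J(w_0\cdot\nu-n\gamma)x^\gamma=\frac{q^{-l_0}\Gamma_{w_0}(\nu)\,P_\nu(x)}{\prod_{\alpha>0}(1-qx^\alpha)(1-q^{-1}x^\alpha)} .
\]
Apply $\dagger$ to the coefficients. It fixes the left side and the denominator, and it sends $q^{-l_0}\Gamma_{w_0}(\nu)$ to $\Gamma_{w_0}(\nu)$. So $P_\nu^\dagger=q^{-l_0}P_\nu$.

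Let $P_\nu^\pm$ be the value of $P_\nu$ at $x^\gamma=q^{\pm\hgt\gamma}$. By Proposition \ref{residues}(3), applied to $w_0$, we have $P_\nu^+=P_\nu^-$. Therefore $(P^-_\nu)^\dagger=q^{-l_0}P_\nu^+=q^{-l_0}P_\nu^-$.

By Proposition \ref{residues}(2), $P_\nu^-=W(q)\tau_\nu$ with $W(q)=\sum_wq^{l(w)}$. Since $W(q)^\dagger=q^{-l_0}W(q)$ and $W(q)$ is not a zero divisor in $K$, the proposition follows.
\end{proof}

\subsection{The top cohomology}

\begin{Proposition}\label{top}
For $\gamma\gg0$, the space $H^i(\uu^+,M)_{\nu-n\gamma}$ vanishes for $i>2\hgt\gamma$. For $i=2\hgt\gamma$ it is isomorphic to $\V_\nu$ as a representation of the braid group.
\end{Proposition}

\begin{proof}
Let $\lambda\in\bar\A$. Combine Theorem \ref{BFS}, Lemma \ref{spec}, the purity in Lemma \ref{cone}(1) and Theorem \ref{trace}. They show that $H^i(\uu^+,L(\lambda))_\mu$ has dimension $(-1)^i$ times the rank of the weight $i$ part of $S^\lambda(\mu)$.

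First let $\lambda\in\A$. Then $S^\lambda(\nu-n\gamma)=0$ unless $\lambda=\nu$. For $\lambda=\nu$ it is the coefficient of $x^\gamma$ in $\prod(1-qx^\alpha)^{-1}$, a monic polynomial in $q$ of degree $\hgt\gamma$. So the cohomology of $L(\nu)$ in weight $\nu-n\gamma$ is one-dimensional in degree $2\hgt\gamma$ and vanishes in higher degrees.

Now let $\lambda=\sigma\in\bar\A\setminus\A$. The series $S^\sigma$ is supported on singular weights, so $\tau_\mu(T^\sigma)=0$ for all $\mu$ by Proposition \ref{residues}(2). By \eqref{limit}, the module $L=L(\sigma)$ has the following property:
\[
\text{for every }\mu,\quad H^i(\uu^+,L)_{\mu-n\gamma}=0\quad\text{when }\gamma\gg0\text{ and }i\geq2\hgt\gamma .
\]
As a graded $\uu^+$-module, $L(\sigma)\otimes E$ has a finite filtration whose quotients are weight shifts of $L(\sigma)$. So the property passes to $L(\sigma)\otimes E$, and by (Q2) to $M'$.

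This proves the vanishing. It also shows that in degree $2\hgt\gamma$ the natural map
\[
\Hom(L(\nu),M)\otimes H^{2\hgt\gamma}(\uu^+,L(\nu))_{\nu-n\gamma}\longrightarrow H^{2\hgt\gamma}(\uu^+,M)_{\nu-n\gamma}
\]
is surjective, with kernel coming from $\Hom(L(\nu),M')$. The map commutes with the braid group action.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The weights of the coefficients of $N_r$ are bounded uniformly in $r$ and in the field, by Theorem \ref{trace}. So we can fix one $\gamma\gg0$ for which Proposition \ref{top} holds and the two sides of \eqref{limit} agree in weights $\geq0$, for $\mu=\nu$ and all $r$. Define the Tate twist
\[
\VV_\nu=\HH^{2\hgt\gamma}_{\nu-n\gamma}(\hgt\gamma).
\]
By Theorem \ref{BFS}, Lemma \ref{spec} and Proposition \ref{top}, this sheaf is lisse and has the required rank and monodromy. Its weights are $\leq0$.

By Theorem \ref{trace} and Proposition \ref{top}, $q^{-\hgt\gamma}S_r(\nu-n\gamma)$ equals the class of the stalk $\VV_{\nu,r}$ plus terms of negative weight. The product in \eqref{limit} equals $1$ plus terms of negative weight. Hence $\tau_\nu$ has weights $\leq0$, and its weight $0$ part is that of $\VV_{\nu,r}$. By Proposition \ref{selfdual}, $\tau_\nu$ also has weights $\geq0$. So $\tau_\nu$ is exactly the class of the weight $0$ part of $\VV_{\nu,r}$.

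It remains to compare ranks. Taking Euler characteristics in Theorems \ref{trace} and \ref{BFS}, and using the PBW basis of $\uu^+$, we get
\[
\rk S_r=\operatorname{ch}M\cdot\prod_{\alpha>0}\frac{1-e^{-\alpha}}{1-x^\alpha},\qquad\text{hence}\qquad
\rk N_r=\operatorname{ch}M\cdot\prod_{\alpha>0}(1-e^{-\alpha}).
\]
By \eqref{deftau} and (Q3), $\rk\tau_\nu=\dim\V_\nu$, which is the rank of $\VV_\nu$. Thus $\VV_{\nu,r}$ is pure of weight $0$ and its class is $\tau_\nu$. The same argument applies to points of $\CC$ over any $k_e$. \qed

\section{The rank one case}\label{sec:rankone}

\subsection{Proof of Theorem \ref{rankone}}
(1) Put $[j]=\sin(\pi j/n)/\sin(\pi/n)$. Taking quantum dimensions at $e^{\pi i/n}$ in the fusion rules gives
\[
\sum_\nu[\nu+1]\dim\V_\nu=\prod_a[\lambda_a+1].
\]
We have $[\nu+1]\geq1$ and $0\leq[\lambda+1]\leq[2]^\lambda$. So $\dim\V_\nu\leq[2]^{\deg r}$, and Theorem \ref{main} applies.

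(2) For $M=L(1)^{\otimes m}$, the representation $\V_\nu$ is, up to a scalar character and Galois conjugation, the Jones representation at $e^{2\pi i/n}$ attached to the diagram with rows $(m\pm\nu)/2$. Freedman, Larsen and Wang \cite[Theorem 0.1]{FLW} proved that for $m\geq5$, $n\geq5$ and $n\neq6$, the closure of its image contains $SU(D)$. The property that the Zariski closure contains $SL_D$ is unaffected by Galois conjugation, by scalar twists, and by passing to a subgroup of finite index. So the geometric monodromy group of $\VV_\nu$ contains $SL_D$, both on $\CC$ and on its ordered cover.

By purity, $|\tau_\nu|^{2j}$ is the trace function of $(\VV_\nu\otimes\VV_\nu^\vee)^{\otimes j}$. The geometric invariants of this sheaf are its $GL_D$-invariants, so Frobenius acts trivially on them. Their dimension is $\int_{U(D)}|\tr U|^{2j}dU$. By the trace formula and \cite{De}, the average of $|\tau_\nu(r)|^{2j}$ over $\CC(k)$ differs from this integral by $O(q^{-1/2})$. The implied constant is controlled by Betti numbers, which are bounded independently of $q$ by Lemma \ref{spec}.

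For irreducible $r$, apply the same argument to the twist of the ordered cover by an $m$-cycle. Its $k$-points map $m$-to-one onto the irreducible polynomials. Since $|\tau_\nu|\leq D$, convergence of moments gives convergence in distribution.

(3) For $n=4$ and $n=6$ the Jones representations have finite image \cite{Jo}. So the geometric monodromy group is finite, of order bounded in terms of $m$. The Frobenius elements of the points of $\CC(k)$ lie in a single coset of this group. \qed

\subsection{An example}
Let $n=4$, let $r$ be squarefree of degree $4$, and take $\nu=2$. Then $\dim\V_2=2$. In the notation of Lemma \ref{kubota} we have $E_5=G_1+(q-1)E_1$, and the partial sums $E_1+E_5+\dots+E_{4j+1}$ are multiplied by $q$ at each later step. Therefore
\[
\tau_2(r)=E_1+\frac{G_1}q=\frac{G_1}{q}\Bigl(1+\sum_{t\in k}\bar\chi(r(t))\Bigr).
\]
The sum over $t$ involves three Frobenius eigenvalues, one of them of weight $0$. The extra term $1$, which is the contribution of $t=\infty$, cancels that eigenvalue. What remains is the rank two $\bar\chi$-part of the first cohomology of the smooth projective curve $w^4=r(T)$, twisted to have weight $0$, as Theorem \ref{main} predicts.

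\end{document}
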